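\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{mthm}{Main Theorem}

\begin{document}

\title[Null-homologous Lagrangian spheres]{Null-homologous Lagrangian spheres in Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lagrangian sphere in a projective Calabi-Yau manifold can be homologically trivial. Our examples are simply connected anticanonical hypersurfaces in toric varieties. They exist in complex dimension $7$ and in infinitely many higher dimensions. This settles the higher dimensional version of a problem raised by Smith and Thomas for $3$-folds. The sphere is the lift of a disc in the base of a quadric fibration, with boundary on the discriminant locus. Both the sphere and the chain which it bounds are described explicitly.
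\end{abstract}

\maketitle

\section{Introduction}

The usual source of Lagrangian spheres in a projective manifold is a degeneration to a variety with nodes. When the manifold is Calabi-Yau, the spheres obtained in this way are homologically essential, because the holomorphic volume form has non-zero integral over them. It is natural to ask whether every Lagrangian sphere in a projective Calabi-Yau manifold is essential. This is true in even complex dimension, where the sphere has self-intersection $\pm 2$. In odd dimension self-intersection gives no information. Smith and Thomas \cite{ST} drew attention to the problem in 2002, pointing out that no homologically trivial Lagrangian sphere was known in a Calabi-Yau $3$-fold. To our knowledge none has been found since in a compact K\"ahler Calabi-Yau manifold of any dimension. In this article we construct such spheres.

\begin{mthm}
Let $a,b\geq 3$ be coprime odd integers and let $n=ab-a-b$. There is a simply connected projective Calabi-Yau $n$-fold $X$, with a Ricci-flat K\"ahler form, which contains an embedded Lagrangian sphere whose class in $H_n(X,\Z)$ is zero.
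\end{mthm}

Theorem \ref{main} specifies the manifolds and the K\"ahler class. The smallest case is $n=7$, and taking $a=3$ gives every $n$ congruent to $7$ or $11$ modulo $12$. We do not settle the case $n=3$ considered in \cite{ST}. Remark \ref{three} explains why the construction stops there.

\subsection{Lagrangian spheres and good relations.}
Smith, Thomas and Yau \cite{STY} showed that disjoint Lagrangian spheres in a symplectic $6$-manifold can be replaced by symplectic $2$-spheres exactly when they satisfy a homological relation with all coefficients non-zero. This is the mirror of Friedman's condition for smoothing nodes \cite{Fr}. A null-homologous sphere is the shortest possible relation of this kind. Without the Calabi-Yau condition such spheres are well known. The graph of the Hopf map gives one in $\C^{k+1}\times\PP^k$ (see \cite{ALP}), and others are found in \cite{STY} inside fibre products involving a non-minimal elliptic surface.

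\subsection{The Calabi-Yau case.}
Earlier results on K\"ahler Calabi-Yau manifolds point in the opposite direction. Hein and Sun \cite{HS} proved that the vanishing cycles of a smoothing of a nodal Calabi-Yau variety have special Lagrangian representatives. Greer \cite{Gr} found Lagrangian spheres in rigid Calabi-Yau $3$-folds which are not vanishing cycles, but these are also essential. There is a parallel question for Lagrangian tori of Maslov class zero. In complex tori and $K3$ surfaces these are always essential, by work of Abouzaid-Smith, Sheridan-Smith and Entov-Verbitsky \cite{AS,SS,EV}.

\subsection{Summary of the construction.}
In \S\ref{family} we define the Calabi-Yau hypersurfaces. In \S\ref{fibration} we choose a singular member of the family and describe a smooth open subset $Y$ of it. Away from a divisor, $Y$ is fibred in affine quadrics over a surface $S$, which is the total space of a line bundle on a compact curve $E$. The discriminant locus $C\subset S$ is a double cover of $E$ branched at only two points, with one point removed. Each smooth fibre contains an $(n-2)$-sphere, which collapses over $C$.

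In \S\ref{local} we write down a disc in $S$, with boundary on $C$, whose lift is a sphere $L\subset Y$. The disc lies over a thin neighborhood of an arc joining the two branch points. We choose the arc so that the boundary of the disc separates $C$. The class of $L$ is then the lift of a closed $2$-cycle of $S$, and in \S\ref{lifts} we show that all such lifts bound in $Y$. Finally, in \S\ref{kahler} we find a global K\"ahler form for which $L$ is Lagrangian and we move $L$ to a smooth member of the family.

Lagrangian spheres over arcs in quadric fibrations on curves are studied by Smith in \cite{Sm}. Lifts of $2$-chains with boundary on a discriminant locus are used by Casta\~no-Bernard and Matessi \cite{CBM} to find relations among vanishing cycles in torus fibrations. Our way of producing the K\"ahler form comes from the theory of rational convexity, as in Duval-Sibony \cite{DS} and Guedj \cite{Gu}.

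\subsection*{Notations.}
A Calabi-Yau $n$-fold is a smooth connected projective variety $X$ of dimension $n$ with $K_X\cong\OO_X$ and $H^i(X,\OO_X)=0$ for $0<i<n$. The smooth locus of a variety $T$ is $T_{\sm}$. We write $dd^c=i\partial\bar\partial$. For the standard facts on toric varieties which we use, see \cite{CLS}.

\section{A family of Calabi-Yau hypersurfaces}\label{family}

\subsection{The ambient toric variety.}
Fix coprime integers $a=2\alpha+1$ and $b=2\beta+1$ with $\alpha,\beta\geq 1$, and put
\[ m=2\alpha\beta-1,\qquad n=2m+1=ab-a-b,\qquad d=2\alpha\beta+\alpha+\beta. \]
Notice that $m\geq 3$ and $2d+1=ab$. Let $(\C^*)^3$ act on $\C^{2m+5}$ with the following coordinates and weights:
\[
\begin{array}{cccccc}
z_0,\ldots,z_m & \xi_1,\ldots,\xi_m & u & x & y & e\\ \hline
1&-1&-1&0&0&0\\
0&0&1&1&1&-2\\
0&1&0&\alpha&\beta&1
\end{array}
\]
We write $z=(z_1,\ldots,z_m)$ and $\xi=(\xi_1,\ldots,\xi_m)$. Let $T$ be the quotient of the complement of
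\[ \{z_0=0,\ z=0\}\ \cup\ \{u=x=y=0\}\ \cup\ \{\xi=0,\ e=0\}. \]
It is a simplicial projective toric variety of dimension $n+1$. The coordinates $[z_0:z]$ make it a fibre bundle $\pi:T\to\PP^m$. The fibre $P$ is the blow-up of the weighted projective space $\PP(1,2,\ldots,2,a,b)$, with coordinates $u,\xi,x,y$, along $\{u=x=y=0\}$. Its exceptional divisor is $\{e=0\}$.

Since $a$ and $b$ are coprime, the torus acts freely except over the two sections of $\pi$ given by
\begin{equation}\label{sing}
 \{\xi=0,\ u=y=0\}\qquad\text{and}\qquad\{\xi=0,\ u=x=0\}.
\end{equation}
These form the singular locus of $T$.

\subsection{Anticanonical hypersurfaces.}
Adding up the weights, we see that $-K_T$ has degree $(0,1,d)$. Among its sections are the monomials
\[ x^be^{\beta},\quad y^ae^{\alpha},\quad (uz_j)^{ab}e^{d},\quad x(\xi_iz_j)^{d-\alpha},\quad y(\xi_iz_j)^{d-\beta},\quad uz_j(\xi_iz_j)^{d}. \]
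Those of the first three kinds have no common zero where $e\neq0$. The others have no common zero where $\xi\neq 0$. Hence $-K_T$ is a globally generated line bundle. Its restriction $-K_P$ to a fibre is ample, because the nef cone of $P$ is spanned by the degrees $(0,1)$ and $(1,\max\{\alpha,\beta\})$, while $d>\max\{\alpha,\beta\}$. It follows that
\[ \mathcal L=\OO_T(-K_T)\otimes\pi^*\OO_{\PP^m}(1) \]
is ample on $T$.

Let $\mathcal M\subset|-K_T|$ be the set of hypersurfaces which are smooth and contained in $T_{\sm}$.

\begin{prop}\label{cy}
The set $\mathcal M$ is Zariski open and non-empty. Every $X\in\mathcal M$ is a simply connected Calabi-Yau $n$-fold.
\end{prop}

\begin{proof}
The only anticanonical monomials which involve neither $\xi$ nor $u$ are $x^be^\beta$ and $y^ae^\alpha$. If both occur in the equation of $X$, then $X$ misses (\ref{sing}). The first statement now follows from Bertini's theorem. Adjunction gives $K_X\cong\OO_X$. We have $H^i(T,\OO_T)=0$ for $i>0$ and, by Serre duality, $H^i(T,\OO_T(K_T))=0$ for $i\leq n$. The sequence
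\[ 0\to\OO_T(K_T)\to\OO_T\to\OO_X\to0 \]
then shows that $X$ is connected and that $H^i(X,\OO_X)=0$ for $0<i<n$.

The members of $\mathcal M$ are diffeomorphic, so to compute $\pi_1(X)$ we may take $X$ general. Every anticanonical monomial on $P$ becomes one on $T$ after multiplication by a power of $z_0$. Thus the general fibre of $\pi|_X$ is a general member of the ample and free linear system $|-K_P|$, and it lies in $P_{\sm}$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, it is connected and has the same fundamental group as $P_{\sm}$. This group is trivial, since $P_{\sm}$ contains the affine space $\{u=e=1\}$ as a Zariski open subset.

Now let $V\subset\PP^m$ be the open set over which $\pi|_X$ is smooth. The subvariety $X\cap\{\xi=0,\ u=0\}$ is a section of $\pi|_X$. Therefore $\pi_1(X\cap\pi^{-1}(V))$ is generated by loops in this section. These loops are contractible in $X$, since the section is a copy of $\PP^m$. As $\pi_1(X\cap\pi^{-1}(V))\to\pi_1(X)$ is surjective, $X$ is simply connected.
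\end{proof}

\begin{ex}
For $(a,b)=(3,5)$ we obtain a Calabi-Yau $7$-fold fibred over $\PP^3$. The general fibre is a crepant resolution of a hypersurface of degree $15$ in $\PP(1,2,2,2,3,5)$.
\end{ex}

The rest of the article is devoted to the proof of the following result.

\begin{thm}\label{main}
Let $X\in\mathcal M$ and let $\omega$ be any K\"ahler form on $X$ in the class $c_1(\mathcal L|_X)$. Then $(X,\omega)$ contains an embedded Lagrangian submanifold, diffeomorphic to $S^n$, whose class in $H_n(X,\Z)$ is zero.
\end{thm}

By Yau's theorem we may take $\omega$ to be Ricci-flat, so this implies the Main Theorem.

\section{An explicit quadric fibration}\label{fibration}

\subsection{The base curve.}
Let $(\C^*)^2$ act on coordinates $x,y,e,s$ with degrees $(1,\alpha)$, $(1,\beta)$, $(-2,1)$ and $(0,1)$. Let $B$ be the quotient of the complement of $\{x=y=0\}\cup\{e=s=0\}$. This is a projective toric surface, and the action is free except over the two points $\{s=x=0\}$ and $\{s=y=0\}$. As for $P$, the sheaf $\OO_B(1,d)$ is an ample and globally generated line bundle. Consider its section
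\[ F(x,y,e,s)=y^ae^{\alpha}-x^be^{\beta}-xs^{d-\alpha} \]
and the curve $E=\{F=0\}$. The action is free over $E$, so we have line bundles
\[ W=\OO_B(1,0)|_E,\qquad M=\OO_B(0,1)|_E. \]
We regard $s$ as a section of $M$ and $e$ as a section of $M\otimes W^{-2}$.

\begin{lem}\label{curve}
The curve $E$ is smooth and connected. The section $s$ has exactly one zero $p\in E$, and the section $e$ has exactly one zero $q\in E$. These zeros are simple and distinct.
\end{lem}

\begin{proof}
The curve is connected because it is ample. Where $es\neq0$, the derivatives $\partial_yF$ and $\partial_sF$ cannot both vanish, since $(x,y)\neq(0,0)$.

If $e=0$ at a point of $E$, then $s\neq0$ and hence $x=0$. In the chart $y=s=1$ the equation is $e^\alpha-x^be^\beta-x=0$. So $E$ is smooth at this point and $e$ is a local coordinate on it.

If $s=0$ at a point of $E$, then $x$, $y$ and $e$ are non-zero. Since $a$ and $b$ are coprime, the function $y^ae^\alpha/x^be^\beta$ is a coordinate on the orbit $\{s=0,\ xye\neq0\}\cong\C^*$. Therefore $E$ meets this orbit once, transversally.
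\end{proof}

\subsection{A special hypersurface.}
The polynomial
\[ Q=\sum_{i=1}^m\xi_iz_i+eu^2z_0^2 \]
has degree $(0,0,1)$ on $T$. Hence
\[ G=F(x,y,e,Q) \]
is a section of $-K_T$. Let $U\subset T$ be the open set where $(x,y)\neq(0,0)$ and $(e,Q)\neq(0,0)$. Setting $s=Q$ defines a morphism $U\to B$. The preimage of $E$ is
\[ Y=U\cap\{G=0\}. \]
Since the action is free over $E$, we have $Y\subset T_{\sm}$. As a scheme, $Y$ is the hypersurface
\begin{equation}\label{Y}
 \sum_{i=1}^m\xi_iz_i+eu^2z_0^2=s
\end{equation}
in the total space of the vector bundle $(W\oplus M^{\oplus m})\boxtimes\OO(-1)$ over $E\times\PP^m$, where $(u,\xi)$ are the fibre coordinates. Indeed, on a solution of (\ref{Y}) with $e=0$ we have $s\neq0$ and so $\xi\neq0$. Thus every solution defines a point of $U$.

\begin{lem}\label{smooth}
The scheme $Y$ is smooth. In other words $G$ vanishes transversally along $Y$.
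\end{lem}

\begin{proof}
At a singular point of (\ref{Y}), the derivatives in $\xi$ give $z=0$, so we may set $z_0=1$. The derivatives in $z$ and $u$ give $\xi=0$ and $eu=0$. The equation then gives $s=0$. So the point lies over $p$, where $e\neq0$, and $u=0$. But then the derivative along $E$ is non-zero, because $s$ has a simple zero.
\end{proof}

Let $S$ be the total space of $W\to E$, with fibre coordinate $u$. On $S$ we have the section
\[ \sigma=s-eu^2 \]
of the pull back of $M$. Setting $z_0=1$, the open set $Y\cap\{z_0\neq0\}$ is fibred over $S$ in the affine quadrics $\sum\xi_iz_i=\sigma$. The discriminant locus of this fibration is the curve
\[ C=\{\sigma=0\}\subset S. \]
Over $E-\{p,q\}$ it is an unramified double cover, with non-trivial monodromy around both $p$ and $q$.

\subsection{The choice of an arc.}\label{arc}
The homology class of our sphere will depend on an arc from $q$ to $p$, which we now choose.

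\begin{lem}\label{arc_lem}
There exist a section $\tau_0$ of $\OO_B(1,d)$, an open set $\Delta\subset E$ and a holomorphic coordinate $t$ identifying $\Delta$ with a round disc in $\C$, such that:
\begin{itemize}
\item[i)] $\tau_0$ has no zeros on $\Delta$;
\item[ii)] $q$ and $p$ lie in $\Delta$, with $t(q)=0$ and $t(p)=1$;
\item[iii)] if $\gamma\subset\Delta$ is the segment $[0,1]$, then the double cover $C\to E$ is trivial over $E-\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\chi:H_1(E-\{p,q\},\Z/2)\to\Z/2$ be the monodromy of the cover. Take any embedded arc $\gamma'$ from $q$ to $p$. The difference between $\chi$ and intersection with $\gamma'$ vanishes on small loops around $p$ and $q$. It is therefore given by intersection with a class in $H_1(E,\Z/2)$. If this class is zero, put $\gamma_0=\gamma'$. Otherwise represent it by a simple closed curve disjoint from $\gamma'$, and let $\gamma_0$ be a band sum of $\gamma'$ with this curve. In both cases $\gamma_0$ is a smooth embedded arc from $q$ to $p$, and $\chi$ is intersection with $\gamma_0$.

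Since $\OO_B(1,d)$ is globally generated and $\gamma_0$ has real dimension one, a generic section $\tau_0$ has no zeros on $\gamma_0$. Let $\Delta$ be a neighborhood of $\gamma_0$, homeomorphic to a disc, on which $\tau_0$ has no zeros. The Riemann mapping theorem, followed by an affine map of $\C$, gives a coordinate satisfying (ii). The arcs $\gamma$ and $\gamma_0$ are homotopic in $\Delta$ relative to their endpoints. Thus $\chi$ is also intersection with $\gamma$, which proves (iii).
\end{proof}

By Lemma \ref{curve} there is a holomorphic frame of $M$ over $\Delta$ in which $s=1-t$. Since a nowhere vanishing holomorphic function on $\Delta$ has a square root, we can then choose a frame of $W$ in which $e=t$. Denote by $w$ the coordinate of $u$ in this frame. The part of $Y\cap\{z_0\neq0\}$ which lies over $\Delta$ becomes
\begin{equation}\label{chart}
 Y_\Delta=\Big\{(t,w,z,\xi)\in\Delta\times\C\times\C^m\times\C^m\ \Big|\ t(1+w^2)+\sum_{i=1}^m\xi_iz_i=1\Big\}.
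\end{equation}
We also fix a closed round disc $\Delta'\subset\Delta$ and a number $\epsilon>0$ such that $\Delta'$ contains all points at distance at most $\epsilon$ from $\gamma$.

\section{The local model}\label{local}

We have no control on the size of $\Delta$. We therefore need a sphere in (\ref{chart}) whose projection to the $t$-plane stays close to $\gamma$.

\subsection{The sphere.}
On the region $\im w>0$ introduce the holomorphic coordinates
\[ \zeta=\frac{w-i}{w+i},\qquad \eta=t(w+i)^2, \]
where $|\zeta|<1$. We have
\begin{equation}\label{coords}
 \zeta\eta=t(1+w^2),\qquad t=-\frac{\eta(1-\zeta)^2}{4},\qquad 1+|w|^2=\frac{2(1+|\zeta|^2)}{|1-\zeta|^2}.
\end{equation}
For $\zeta\neq0$ the second formula can be written as $t=\zeta\eta\,J(\zeta)$, where
\[ J(\zeta)=\frac{2-\zeta-\zeta^{-1}}{4}. \]
The function $J$ maps the punctured unit disc biholomorphically onto $\C-[0,1]$. It sends circles centred at $0$ to ellipses with foci $0$ and $1$.

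For $0\leq\mu<1$ let
\[ h(\mu)=\frac{\epsilon}{(1+\mu)\sqrt{1-\mu}} \]
and define
\begin{equation}\label{L}
 L=\Big\{\ \eta=h(|\zeta|^2)\,\bar\zeta,\quad \xi=\bar z,\quad |\zeta|^2h(|\zeta|^2)+|z|^2=1\ \Big\}.
\end{equation}

\begin{lem}\label{sphere}
The set $L$ is a submanifold of $Y_\Delta$ diffeomorphic to $S^n$, and it lies over $\Delta'$.
\end{lem}

\begin{proof}
The function $\mu h(\mu)$ has positive derivative and maps $[0,1)$ onto $[0,\infty)$. Hence $\zeta\mapsto h(|\zeta|^2)^{1/2}\zeta$ is a diffeomorphism from the unit disc to $\C$. Together with $z$, it identifies $L$ with the unit sphere in $\C\times\C^m$. On $L$ we have $\zeta\eta+\sum\xi_iz_i=1$, which is the equation in (\ref{chart}).

It remains to estimate $t$ on $L$. If $\zeta=0$ then $t=0$. Otherwise write $\zeta=re^{i\vartheta}$. Since $J(e^{i\vartheta})\in[0,1]$ and
\[ |J(\zeta)-J(e^{i\vartheta})|\leq\tfrac14(r^{-1}-r), \]
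and since $\zeta\eta=r^2h(r^2)\in[0,1]$, we obtain
\[ \dist(t,\gamma)\leq\tfrac14\,r^2h(r^2)(r^{-1}-r)=\frac{\epsilon\, r\sqrt{1-r^2}}{4(1+r^2)}\leq\epsilon. \qedhere \]
\end{proof}

\subsection{A local K\"ahler potential.}
Consider the function
\[ \Phi=\log(1+|w|^2)+4\epsilon^{-2}|t|^2(1+|w|^2)^2+|z|^2+|\xi|^2. \]
It is smooth and strictly plurisubharmonic on $\C^{2m+2}$, because
\[ |t|^2(1+|w|^2)^2=|t|^2+2|tw|^2+|tw^2|^2. \]
In particular $dd^c\Phi$ is a K\"ahler form on the whole of $Y_\Delta$.

\begin{lem}\label{lagr}
The form $dd^c\Phi$ restricts to zero on $L$.
\end{lem}

\begin{proof}
By (\ref{coords}), on the region $\im w>0$ the function $\Phi$ differs by a pluriharmonic function from
\[ \Psi(|\zeta|^2,|\eta|^2)+|z|^2+|\xi|^2, \]
where $\Psi(\mu,\nu)=\log(1+\mu)+\epsilon^{-2}\nu(1+\mu)^2$. The form $dd^c(|z|^2+|\xi|^2)$ vanishes on $\{\xi=\bar z\}$. So it is enough to show that $dd^c\Psi$ vanishes on the surface $\{\eta=h(|\zeta|^2)\bar\zeta\}\subset\C^2$. By continuity we may assume $\zeta\neq0$.

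Up to a constant factor, $d^c\Psi$ equals $\mu\Psi_\mu\,d\arg\zeta+\nu\Psi_\nu\,d\arg\eta$. On the surface we have $\arg\eta=-\arg\zeta$ and $\nu=\mu h(\mu)^2$. Therefore $d^c\Psi$ restricts to a multiple of
\[ \mu\Psi_\mu-\nu\Psi_\nu=\frac{\mu}{1+\mu}-\epsilon^{-2}\mu\,h(\mu)^2(1+\mu)(1-\mu), \]
which is zero by the definition of $h$.
\end{proof}

\section{Lifts of $2$-cycles}\label{lifts}

In this section we compute the homology class of $L$.

\subsection{The lifting map.}
Choose a Hermitian metric on $M$ for which the frame of \S\ref{arc} has length one over $\Delta'$. Let $S^{2m-1}\subset\C^m$ be the unit sphere. Define a continuous map
\[ \Theta:S\times S^{2m-1}\to Y \]
by sending $(v,\theta)$ to the point over $v$ with coordinates
\[ z_0=1,\qquad z=|\sigma(v)|^{1/2}\,\theta,\qquad \xi=\frac{\sigma(v)}{|\sigma(v)|^{1/2}}\,\bar\theta. \]
For $v\in C$ this is to be read as $z=\xi=0$, so the sphere collapses over the discriminant locus. We identify $C$ with its image in $Y$. The \emph{lift} of a class $c\in H_2(S,\Z)$ is
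\[ \Theta_*\big(c\times[S^{2m-1}]\big)\in H_n(Y,\Z). \]

\begin{lem}\label{lift_zero}
The lift of every class in $H_2(S,\Z)$ is zero.
\end{lem}

\begin{proof}
The group $H_2(S,\Z)$ is generated by the zero section $E=\{u=0\}$, on which $\sigma=s$. Let $N$ be the quotient of $[0,1]\times S^{2m-1}$ obtained by collapsing the Hopf circles in $\{0\}\times S^{2m-1}$. This is the complement of an open ball in $\PP^m$. In particular it is a compact oriented manifold with boundary $\{1\}\times S^{2m-1}$. It is enough to extend $\Theta|_{E\times S^{2m-1}}$ continuously to $E\times N$.

For $v\in E$ and $(\kappa,\theta)\in[0,1]\times S^{2m-1}$, put $\lambda=\kappa|s(v)|^{1/2}+1-\kappa$. Send $(v,\kappa,\theta)$ to the point over $v$ with homogeneous coordinates
\[ z_0=\kappa,\qquad z=\lambda\theta,\qquad u=0,\qquad \xi=\frac{s(v)}{\lambda}\,\bar\theta. \]
We have $\lambda=0$ only when $\kappa=1$ and $v=p$, and there we set $\xi=0$. The map is continuous at these points because $|\xi|\leq|s(v)|^{1/2}/\kappa$. The coordinates $(z_0,z)$ never vanish simultaneously and equation (\ref{Y}) holds, so the map takes values in $Y$. For $\kappa=1$ it coincides with $\Theta$. For $\kappa=0$ it is given by
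\[ (z_0,z,u,\xi)=(0,\ \theta,\ 0,\ s(v)\bar\theta). \]
Since $z$ and $\xi$ have weights $1$ and $-1$ under the first factor of the torus, this point of $Y$ is unchanged when $\theta$ is multiplied by a complex number of modulus one. Hence the map descends to $E\times N$.
\end{proof}

\subsection{The class of the sphere.}
We now use the choice of $\gamma$.

\begin{lem}\label{is_lift}
The class $[L]\in H_n(Y,\Z)$ is the lift of a class in $H_2(S,\Z)$.
\end{lem}

\begin{proof}
Let $r_0\in(0,1)$ be defined by $r_0^2h(r_0^2)=1$. The projection of $L$ to $S$ is the disc
\[ D=\big\{\eta=h(|\zeta|^2)\,\bar\zeta,\ \ |\zeta|\leq r_0\big\}. \]
In our frame $\sigma=1-\zeta\eta$. This is real and positive in the interior of $D$ and it vanishes on $\partial D$. Comparing with (\ref{L}), we see that $\Theta(D\times S^{2m-1})=L$. Moreover $\Theta$ maps $(D-\partial D)\times S^{2m-1}$ homeomorphically onto $L\cap\{z\neq0\}$.

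We claim that $\partial D$ bounds a compact surface in $C$. Over $\Delta$ the equation of $C$ is $t(1+w^2)=1$. If $w$ is real then $t\in\gamma$. So over $\Delta-\gamma$ the two sheets of $C$ are $\{\im w>0\}$ and $\{\im w<0\}$. On the first sheet $t=J(\zeta)$. Thus $\partial D$ is the part of this sheet which lies over the ellipse $J(\{|\zeta|=r_0\})$. This ellipse lies in $\Delta'$ and bounds an open disc $\Delta_0\subset\Delta'$ containing $\gamma$. By Lemma \ref{arc_lem} (iii), the first sheet extends to a section of $C\to E$ over the whole of $E-\gamma$. The image $C_1$ of $E-\Delta_0$ under this section is a compact oriented surface with boundary $\partial D$. This proves the claim.

Gluing $D$ and $C_1$ along their boundaries gives a closed oriented surface $\Sigma$ in $S$. The map $\Theta$ sends $C_1\times S^{2m-1}$ to $C_1$. Hence it sends $\Sigma\times S^{2m-1}$ to the space $L\cup C_1$, which is obtained by attaching a surface to $L$ along a circle. Since $n>2$, the group $H_n(L\cup C_1,\Z)$ is generated by $[L]$. Since $\Theta$ is a homeomorphism over an open subset of $L$, the lift of $[\Sigma]$ is $\pm[L]$.
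\end{proof}

The two lemmas together give the following.

\begin{cor}\label{null}
The class of $L$ in $H_n(Y,\Z)$ is zero.
\end{cor}

\section{K\"ahler forms}\label{kahler}

\subsection{Extending a local potential.}
Let $\tau$ be a non-zero section of the ample line bundle $\mathcal L$, and let $T^\circ=\{\tau\neq0\}$. This is an affine variety. The \emph{hull} of a compact set $K\subset T^\circ$ is the compact set
\[ \widehat K=\big\{v\in T^\circ\ \big|\ |f(v)|\leq\max_K|f|\ \text{ for all regular functions $f$ on }T^\circ\big\}. \]
The next lemma is a version of a standard argument (compare \cite{DS,Gu}).

\begin{lem}\label{extend}
Suppose that $\widehat K\subset T_{\sm}$. Let $\varphi$ be a smooth strictly plurisubharmonic function on an open neighborhood $\mathcal U\subset T^\circ\cap T_{\sm}$ of $\widehat K$. Then there is a K\"ahler form on $T_{\sm}$ which equals $dd^c\varphi$ near $K$ and whose class is a positive multiple of $c_1(\mathcal L)$.
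\end{lem}

\begin{proof}
We first find regular functions $f_1,\ldots,f_l$ on $T^\circ$ such that $\rho=\sum|f_i|^2$ satisfies:
\begin{equation}\label{rho}
 \rho<1\ \text{ on }K,\qquad \{\rho\leq2\}\ \text{ is a compact subset of }\mathcal U.
\end{equation}
Take the coordinates of a closed embedding of $T^\circ$ in affine space. Rescale them so that the sum $\rho_0$ of their squared moduli is less than $1/2$ on $K$. The set $\{\rho_0\leq2\}-\mathcal U$ is compact and disjoint from $\widehat K$. It is therefore covered by finitely many sets $\{|f|>2\}$, where $f$ is regular and $\max_K|f|<1$. Adding high powers of these functions to the list gives (\ref{rho}).

Choose $k$ so that $\mathcal L^k$ is very ample and all the $\tau^kf_i$ extend to sections of $\mathcal L^k$. Add to the list small multiples of the functions $\tau'/\tau^k$, where $\tau'$ runs over a basis of $H^0(T,\mathcal L^k)$. This preserves (\ref{rho}). Now $[1:f_1:\cdots:f_l]$ extends to an embedding of $T$. So $dd^c\log(1+\rho)$ extends to a K\"ahler form $\omega_0$ on $T_{\sm}$, whose class is a positive multiple of $c_1(\mathcal L)$.

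For small $\kappa>0$, the function $\log(5/2)+\kappa\varphi$ is strictly greater than $\log(1+\rho)$ on $\{\rho\leq1\}$ and strictly smaller on $\{\rho=2\}$. Let $\psi$ be a regularized maximum of these two functions on $\mathcal U$ (see \cite[Chapter I, Lemma 5.18]{De}). It is smooth and strictly plurisubharmonic. If the regularization parameter is small, $\psi$ equals the first function near $K$ and the second one near $\{\rho=2\}$. The form equal to $\kappa^{-1}dd^c\psi$ on $\{\rho\leq2\}$ and to $\kappa^{-1}\omega_0$ elsewhere has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
We apply Lemma \ref{extend} to $K=L$ and then we deform the hypersurface $\{G=0\}$.

\medskip

{\it Step 1: the hull of $L$.} Let $\tau_0$ be as in Lemma \ref{arc_lem} and put
\[ \tau=z_0\,\tau_0(x,y,e,Q)\in H^0(T,\mathcal L). \]
Every monomial of degree $(1,d)$ in $x,y,e,s$ contains one of $x,y$ and one of $e,s$. Hence $T^\circ\subset U$, and $T^\circ$ maps to the affine surface $B^\circ=\{\tau_0\neq0\}$. By Lemma \ref{arc_lem} (i) we have $L\subset Y_\Delta\subset T^\circ$.

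We claim that $\widehat L\subset Y_\Delta$. The regular function $g=G/\tau_0(x,y,e,Q)$ vanishes on $L$, so $\widehat L\subset Y\cap\{z_0\neq0\}$. Now consider the smooth affine curve $E^\circ=E\cap B^\circ$. The set $E^\circ-\Delta'$ is connected and not relatively compact in $E^\circ$. By Runge's theorem for open Riemann surfaces \cite[\S25]{Fo}, for each point of $E^\circ-\Delta'$ there is a holomorphic function on $E^\circ$ whose modulus at that point exceeds its maximum on $\Delta'$. We may take this function to be regular, since holomorphic functions on a smooth affine variety are locally uniform limits of regular ones. It then extends to $B^\circ$ and pulls back to $T^\circ$. As $L$ lies over $\Delta'$, so does $\widehat L$. This proves the claim.

\medskip

{\it Step 2: a K\"ahler form vanishing on $L$.} Extend $\Phi|_{Y_\Delta}$ to a smooth function $\tilde\Phi$ on a neighborhood of $\widehat L$ in $T_{\sm}$. By Lemma \ref{smooth}, at points of $Y_\Delta$ the form $dd^c|g|^2$ is semipositive and its kernel is the tangent space of $Y$. On this kernel $dd^c\tilde\Phi$ is positive. Since $\widehat L$ is compact, for a large constant $A$ the function
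\[ \varphi=\tilde\Phi+A|g|^2 \]
is strictly plurisubharmonic on a neighborhood of $\widehat L$. Lemma \ref{extend} gives a K\"ahler form on $T_{\sm}$ whose restriction to $Y$ equals $dd^c\Phi$ near $L$. Let $\omega_T$ be its multiple in the class $c_1(\mathcal L)$. By Lemmas \ref{sphere} and \ref{lagr}, $L$ is a Lagrangian sphere in $(Y,\omega_T|_Y)$.

\medskip

{\it Step 3: passing to a smooth hypersurface.} By Corollary \ref{null} there is a relatively compact open subset $Y'\subset Y$, containing $L$, such that $[L]=0$ in $H_n(Y',\Z)$. Let $G'$ be the equation of a member of $\mathcal M$ and let
\[ X_\delta=\{G+\delta G'=0\}. \]
Since $\mathcal M$ is Zariski open, $X_\delta\in\mathcal M$ for all small $\delta>0$. By Lemma \ref{smooth} and the implicit function theorem, for small $\delta\geq0$ there are embeddings $\iota_\delta:Y'\to X_\delta$, depending smoothly on $\delta$, such that $\iota_0$ is the inclusion.

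The forms $\omega_\delta=\iota_\delta^*\omega_T$ are symplectic. A tubular neighborhood of $L$ in $Y'$ has trivial second cohomology, so on it we can write $\partial_\delta\omega_\delta=d\vartheta_\delta$, with $\vartheta_\delta$ depending smoothly on $\delta$. Since $L$ is compact, the flow $\phi_\delta$ of the corresponding Moser vector field is defined near $L$ for small $\delta$. It satisfies $\phi_\delta^*\omega_\delta=\omega_0$. Therefore
\[ L_\delta=\iota_\delta(\phi_\delta(L)) \]
is an embedded Lagrangian sphere in $(X_\delta,\omega_T|_{X_\delta})$. Its class in $H_n(X_\delta,\Z)$ is $(\iota_\delta)_*[L]=0$.

\medskip

{\it Step 4: arbitrary $X$ and $\omega$.} The set $\mathcal M$ is connected. By Moser's theorem the manifolds $(X,\omega_T|_X)$, for $X\in\mathcal M$, are all symplectomorphic. Two cohomologous K\"ahler forms on $X$ are joined by a segment of K\"ahler forms, so they are symplectomorphic as well. The image of $L_\delta$ under these symplectomorphisms is the required sphere. \qed

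\subsection{Final remarks.}

\begin{rem}
Every closed $n$-form has integral zero over the sphere of Theorem \ref{main}. So the sphere is not homologous to a special Lagrangian submanifold, for any Calabi-Yau structure on the underlying manifold. By \cite{HS} it is not a vanishing cycle of a smoothing of a nodal projective Calabi-Yau variety. By the Picard-Lefschetz formula, its Dehn twist acts trivially on $H_*(X,\Z)$.
\end{rem}

\begin{rem}\label{three}
Sections \ref{local} and \ref{lifts} make sense for any compact curve $E$ with line bundles $M\cong\OO(p)$ and $W^2\cong\OO(p-q)$, where $p\neq q$, and for any $m\geq1$. The Calabi-Yau condition is what restricts these data. By adjunction, the canonical bundle of (\ref{Y}) is the pull back of $K_E\otimes W^{-1}\otimes M^{1-m}$. The triviality of this last bundle gives
\[ 2K_E\sim(n-2)\,p-q. \]
So $E$ has genus $(n+1)/4$ and carries a quadratic differential whose only singularities are one zero and one simple pole. In particular $n\equiv3$ modulo $4$. For $n=3$ we would need two distinct linearly equivalent points on an elliptic curve, which is impossible. This is one of the empty strata of quadratic differentials listed by Masur and Smillie \cite{MS}. Thus $7$ is the smallest dimension which the construction can reach.
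\end{rem}

\end{document}
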